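# Regularity of the 3D Navier–Stokes equations via one directional derivative: the whole critical range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a strong solution of the Navier–Stokes equations in $\mathbb R^3$ cannot blow up if $\partial_3u\in L^p_tL^q_x$ with $2/p+3/q=2$, for every $3/2\le q\le\infty$. This was known for $3/2<q\le6$. The new cases include both endpoints, $L^1_tL^\infty_x$ and $L^\infty_tL^{3/2}_x$, without smallness. For $q>3/2$ the direction may vary arbitrarily in time inside a fixed double cone.

## 1. Introduction

Throughout, $T<\infty$ and $u\in C([0,T);H^1)\cap L^2_{\rm loc}([0,T);H^2)$ is a strong solution of
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=0,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^3 .$$
We use three classical facts: $u\in C^1((0,T);H^k)$ for all $k$; $P=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$; and $u$ extends beyond $T$ if $\|\nabla u(t)\|_2$ stays bounded.

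Beirão da Veiga [2] gave a scaling-invariant regularity criterion in terms of $\nabla u$. A much studied problem asks whether one directional derivative suffices, that is, whether blow-up is excluded by
$$\partial_3u\in L^p(0,T;L^q(\mathbb R^3)),\qquad \frac2p+\frac3q=2 .\tag{1.1}$$

### Previous results

* Kukavica and Ziane [12] proved this for $9/4\le q\le3$.
* After work of Cao [4] and others, Chen, Fang and Zhang [6] reached $3/2<q\le 6$. They also treated $q=3/2$ when the norm is small. The survey [16] records this range and lists the endpoint case as open.
* Chen, Le and Qian [7] treated $3/2<q<\infty$ with $L^p$ replaced by the smaller Lorentz space $L^{p,1}$. They note that their method fails for $q=\infty$.
* Kukavica and Ożański [11] treated $3/2<q<\infty$ in spaces that are critical up to a logarithm.

To my knowledge, the problem was open for $6<q\le\infty$, and for $q=3/2$ without smallness.

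### New results

**Theorem 1.** *If (1.1) holds for some $q\in[3/2,\infty]$, then $u$ extends beyond $T$.*

For $q>3/2$ this follows from a stronger statement.

**Theorem 2.** *For each $\gamma\in(0,1]$ there is $\varepsilon_*>0$ with the following property. Let $\mathbf e$ be a unit vector and let $0\le a\in L^1(0,T)$. Suppose that for almost every $t$ there is a unit vector $\beta(t)$ with $|\beta(t)\cdot\mathbf e|\ge\gamma$ and*
$$\big\|\big(|\beta(t)\cdot\nabla u(t)|-a(t)\big)_+\big\|_{L^{3/2}}\le\varepsilon_* .$$
*Then $u$ extends beyond $T$.*

No regularity of $\beta$ is assumed.

**Corollary 3.** *Let $3/2<q\le\infty$ and $2/p+3/q=2$. Suppose that $|\beta(t)\cdot\mathbf e|\ge\gamma>0$ and $\|\beta(t)\cdot\nabla u(t)\|_{L^{q,\infty}}\le n(t)$, with unit vectors $\beta(t)$ and $n\in L^p(0,T)$. Then $u$ extends beyond $T$. In particular, blow-up at time $T$ forces*
$$\int_0^T\min_{i=1,2,3}\|\partial_iu(t)\|_{L^q}^p\,dt=\infty .$$

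### Method

The proof of Theorem 2 uses the idea of Liu and Zhang [15], who studied the condition $u\cdot\beta(t)\in L^2_t\dot H^{3/2}$. They accept a small loss of power in fixed-time anisotropic estimates and track the constant. This gives $f'\le C\sigma^{-1}a(t)f^{1+\sigma}$ for all small $\sigma>0$, and their iteration lemma shows that this family of inequalities keeps $f$ bounded.

We prove such inequalities for a new scaling-invariant quantity: the largest energy per unit thickness in a flat disc, minus a penalty on the aspect ratio of the disc. Energies in thin slabs were used by Chae and Wolf [5], and then in [7, 11, 18]. The new step is to maximize over the position and shape of the disc and to exploit the optimality conditions.

For $q=3/2$ we bound the same quantity by passing to a two-dimensional Euler limit. We then use backward uniqueness as in Escauriaza, Seregin and Šverák [9].

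**Notation.** We write $x=(x_h,x_3)$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. Unless stated otherwise, $C$ and the constants in $\lesssim$ depend at most on $\gamma$.

## 2. A penalized energy

Fix $0<\varepsilon\le1/4$. For $R,H>0$ and $z\in\mathbb R^3$ put
$$\phi_{R,H}(x)=\frac1H\Big\langle \frac{x_h}R\Big\rangle^{-3/2}\Big\langle \frac{x_3}H\Big\rangle^{-4},\qquad \mathcal E(t;z,R,H)=\int|u(t,z+x)|^2\phi_{R,H}(x)\,dx .$$
For $\lambda\ge0$ define
$$M_\lambda(t)=\sup_{z\in\mathbb R^3,\ 0<H\le R}\Big\{\mathcal E(t;z,R,H)-\varepsilon^2\frac{R^2}{H^2}-\varepsilon^2\log(1+\lambda H)\Big\}.$$

**Lemma 2.1.** *$M_\lambda$ is locally Lipschitz on $(0,T)$. The supremum is attained whenever it is positive. For each $t_0\in(0,T)$ there is $\lambda>0$ with $M_\lambda(t_0)\le0$.*

*Proof.* The trace inequality on horizontal planes and Hölder's inequality give
$$\mathcal E\lesssim\|u\|_{H^1}^2,\qquad \mathcal E\le H^{-1}\|u\|_2^2,\qquad \mathcal E\lesssim H(R/H)^{4/3}\|u\|_6^2 .\tag{2.1}$$
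Likewise $|\partial_t\mathcal E|\lesssim\|u\|_{H^1}\|\partial_tu\|_{H^1}$, which proves the first claim.

Suppose $M_\lambda(t)>0$. Along a maximizing sequence, the three bounds in (2.1) control $R/H$, $H$ and $1/H$, in that order. For such $R,H$ we have $\mathcal E\to0$ uniformly as $|z|\to\infty$. So a maximizer exists.

Finally, the third bound gives $H_1>0$ such that $\mathcal E(t_0;z,R,H)\le\varepsilon^2R^2/H^2$ for $H\le H_1$. For $H\ge H_1$, use the first bound and take $\lambda$ large. ∎

**Normalization.** Replacing $u$ by $Hu(H^2t,z+Hx)$ turns $(z,R,H,\lambda)$ into $(0,R/H,1,\lambda H)$. It preserves the values of $\mathcal E$ and of the supremum, and it multiplies $\partial_t\mathcal E$ by $H^2$.

When $z=0$ and $H=1\le R$, we write $\phi=\phi_{R,1}$, $\vartheta=|x_h|^2/(R^2+|x_h|^2)$, and
$$E=\int|u|^2\phi,\qquad D=\int|\nabla u|^2\phi,\qquad Q=R\,\partial_R\mathcal E=\frac32\int\vartheta|u|^2\phi .$$
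The weight satisfies
$$\phi\le1,\qquad|\nabla\phi|+|\Delta\phi|\lesssim\phi,\qquad|\nabla_h\phi|\le\frac3{2R}\vartheta^{1/2}\phi .\tag{2.2}$$
The local energy identity reads
$$\partial_t\mathcal E+2D=\int|u|^2\Delta\phi+F,\qquad F:=\int(|u|^2+2P)\,u\cdot\nabla\phi .\tag{2.3}$$

**Lemma 2.2.** *Suppose $M_\lambda(t)\ge\varepsilon$ is attained at $(0,R,1)$. Put $m=E-\varepsilon^2R^2$, so that $\varepsilon\le m\le M_0(t)$. Then*
$$Q\le2\varepsilon^2R^2,\quad\text{with equality if }R>1,\tag{2.4}$$
$$Q\le\varepsilon^2+\int|u|^2\partial_3(x_3\phi),\tag{2.5}$$
$$\int|u|^2\Delta\phi\le0,\qquad\varepsilon^2R^2\le3m .\tag{2.6}$$
*Moreover, for all $z\in\mathbb R^3$ and $r>0$,*
$$\int|u(z+x)|^2\phi(x)\,dx\le4m,\qquad\int_{B(z,r)}|u|^2\le16\,m\,r\,(1+\log_+r).\tag{2.7}$$

*Proof.* Varying $R$ gives (2.4).

Next vary $(R,H)$ along $(sR,s)$. Since $H\partial_H\phi_{R,H}=-\partial_3(x_3\phi_{R,H})$, we get
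$$Q-\int|u|^2\partial_3(x_3\phi)=\varepsilon^2\frac{\lambda}{1+\lambda},$$
which gives (2.5).

The map $z\mapsto\mathcal E(t;z,R,1)$ is maximal at $0$, so its Laplacian there is nonpositive. This is the first part of (2.6). If $R=1$, the second part is clear. If $R>1$, it follows from $\varepsilon^2R^2=Q/2\le\frac34E=\frac34(m+\varepsilon^2R^2)$.

Thus $E\le4m$, and maximality in $z$ gives the first part of (2.7). Comparison with $(z,r,r)$ gives
$$\mathcal E(t;z,r,r)\le m+\varepsilon^2+\varepsilon^2\log\frac{1+\lambda r}{1+\lambda}\le m(2+\log_+r).$$
Since $\phi_{r,r}\ge1/(8r)$ on $B(0,r)$, the second part follows. ∎

## 3. Estimates for the flux

In this section the time is fixed, $R\ge1$ and $\phi=\phi_{R,1}$. Maximality is not assumed. We write $\|f\|_{s,\phi}=(\int|f|^s\phi)^{1/s}$.

For $b\in\mathbb R^2$ let $\partial_b=\partial_3+b\cdot\nabla_h$. The hypothesis of Theorem 2 will be used in the form
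$$|b|\le1/\gamma,\qquad|\partial_bu(x)|\le a+g(x),\qquad\|g\|_{3/2}\le\varepsilon ,\tag{3.1}$$
where $a\ge0$ is a number and $g\ge0$.

**Lemma 3.1.** *Let $m\ge\varepsilon$ be any number for which (2.7) holds. Put $N=D+m$ and $\Lambda=m/\varepsilon^2\ge4$.*

*(a) We have*
$$\|u\|_{3,\phi}^2\lesssim N,\qquad\big\||u|^2\big\|_{2,\phi}+\|P\|_{2,\phi}\lesssim\sqrt{mN},\qquad\int x_3^2|u|^2\phi\lesssim m .$$
*In particular $|F|\lesssim m\sqrt N$.*

*(b) If (3.1) holds, then for $0<\sigma\le1/2$,*
$$|F|\lesssim R^{-1}\sqrt{QmN}+\varepsilon N+\sigma^{-1}a\,m\,(\Lambda+N/m)^\sigma .$$

*(c) If $\|\partial_3u\|_{3/2}\le G$, then*
$$|F|\le CR^{-1}\sqrt{QmN}+C_G\,m^{1/6}N^{5/6}.$$

*Proof.* For $j\in\mathbb Z^3$ let $I_j=j+(-4,4)^3$, $\alpha_j=\|u\|_{L^2(I_j)}$ and $n_j=\|u\|_{H^1(I_j)}$. By (2.2), $\phi$ is comparable to $\phi(j)$ on $I_j$. Hölder's inequality therefore gives
$$\sum_j\phi(j)\,\alpha_j^{2(1-s)}n_j^{2s}\lesssim m^{1-s}N^s\qquad(0\le s\le1).\tag{3.2}$$

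Call an operator *local* if its value at $x$ depends only on the input in $B(x,2)$. By summing over cubes, a local operator that is bounded on $L^s$ is also bounded on $L^s(\phi^k dx)$ for $|k|\le3$, uniformly in $R$.

**Step 1: the velocity.** Sobolev's inequality gives
$$\|\phi^{1/2}u\|_6^2\lesssim N.\tag{3.3}$$

Next we use Hedberg's argument [10]. Let $S(x)$ be the supremum over $r\le1$ of the averages of $|u|+|\nabla u|$ on $B(x,r)$. The maximal theorem gives $\int S^2\phi\lesssim N$. By Poincaré's inequality and (2.7),
$$|u(x)|\lesssim rS(x)+\sqrt m/r\qquad(0<r\le1).$$
If $S(x)\ge\sqrt m$, choose $r^2=\sqrt m/S(x)$. Otherwise use $|u|\le S$. In both cases $|u|^2\lesssim\sqrt m\,S$. Hence $\int|u|^4\phi\lesssim mN$, and
$$\|u\|_{3,\phi}^3\le E^{1/2}\big\||u|^2\big\|_{2,\phi}\lesssim N^{3/2}.$$

The bound for $\int x_3^2|u|^2\phi$ follows from (2.7) and
$$x_3^2\langle x_3\rangle^{-4}\lesssim\sum_{k\in\mathbb Z}\langle k\rangle^{-2}\langle x_3-k\rangle^{-4}.$$

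**Step 2: the pressure.** We have $P=\Gamma*(u\otimes u)$, where $\Gamma$ is the matrix of distributions $\partial_i\partial_j(4\pi|x|)^{-1}$. Let $\zeta$ be a smooth radial cutoff, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put
$$\Gamma^0=\zeta\Gamma,\qquad\Gamma^1=(\zeta(\cdot/\Lambda)-\zeta)\Gamma,\qquad\Gamma^2=(1-\zeta(\cdot/\Lambda))\Gamma,\qquad P^k=\Gamma^k*(u\otimes u).$$

Convolution with $\Gamma^0$ is a local Calderón–Zygmund operator. Its $L^s$ norm is at most $C\max\{s,(s-1)^{-1}\}$. If $1/s=1-2\sigma/3$, then on the unit cube centred at $j$ the $L^1$ norm of $P^0$ is at most
$$C\sigma^{-1}\|u\|^2_{L^{2s}(I_j)}\lesssim\sigma^{-1}\alpha_j^{2(1-\sigma)}n_j^{2\sigma}.$$
Together with (3.2) and Step 1, this gives
$$\|P^0\|_{1,\phi}\lesssim\sigma^{-1}m(N/m)^\sigma,\qquad\|P^0\|_{2,\phi}\lesssim\sqrt{mN},\qquad\|\phi P^0\|_3\lesssim N.\tag{3.4}$$

For $\rho\ge1$ let $A_\rho(x)=\rho^{-3}\int_{B(x,\rho)}|u|^2$. By (2.7), $\|A_\rho\|_{1,\phi}\lesssim m$ and $\|A_\rho\|_\infty\lesssim m/\rho$. Hence $\|A_\rho\|_{s,\phi}\lesssim m\rho^{-1+1/s}$. Also
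$$|P^1|\lesssim\sum_{k\ge1}A_{2^k},\qquad|P^2|\lesssim\sum_{k\ge1}A_{2^k\Lambda},\qquad\|\Gamma^1\|_1\lesssim\log\Lambda .$$
Therefore
$$\|P^1\|_{1,\phi}\lesssim m\log\Lambda,\qquad\|P^1\|_{2,\phi}+\|P^1\|_{3,\phi}\lesssim m,\qquad\|P^2\|_{2,\phi}\lesssim m\Lambda^{-1/2}=\varepsilon\sqrt m .\tag{3.5}$$
This completes the proof of (a).

**Step 3: proof of (b).** Write
$$u\cdot\nabla\phi=(u_h-u_3b)\cdot\nabla_h\phi+u_3\,\partial_b\phi .$$
By (a) and (2.2), the first term contributes $O(R^{-1}\sqrt{QmN})$ to $F$. By (3.5), $|\int P^2u_3\partial_b\phi|\lesssim\varepsilon m$.

In the remaining terms we integrate $\partial_b$ by parts. The kernels are even, so for $k=0,1$,
$$\int\phi u_3\,\partial_bP^k=\int\partial_b(u\otimes u):V^k,\qquad V^k:=\Gamma^k*(\phi u_3).$$
The remaining terms are thus bounded by $C\int|\partial_bu|\,W\le Ca\|W\|_1+C\varepsilon\|W\|_3$, where
$$W=(|u|^2+|P^0|+|P^1|)\phi+|u||V^0|+|u||V^1| .$$

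By locality, $\|\phi^{-1/2}V^0\|_s\lesssim\|\phi^{1/2}u\|_s$ for $s=2,6$. Hence
$$\big\||u||V^0|\big\|_1\lesssim m,\qquad\big\||u||V^0|\big\|_3\lesssim N.$$
By (2.7),
$$\big\||u||V^1|\big\|_1\le\int|\Gamma^1(z)|\int|u(z+x)||u(x)|\phi(x)\,dx\,dz\lesssim m\log\Lambda .$$

For the $L^3$ norm, note that $\phi(y)\lesssim\langle x_h/R\rangle^{-1}\langle x-y\rangle\langle y_3\rangle^{-4}$. By Cauchy–Schwarz,
$$|V^1(x)|^2\lesssim m\int\langle x-y\rangle^{-6}\phi(y)\,dy\lesssim m\Big\langle\frac{x_h}R\Big\rangle^{-1}\int_{\mathbb R}\langle x_3-y_3\rangle^{-3}\langle y_3\rangle^{-4}dy_3\lesssim m\,\phi(x)^{2/3}.$$
Consequently
$$\big\||u||V^1|\big\|_3\lesssim\sqrt m\,\|u\|_{3,\phi}\lesssim\sqrt{mN}.\tag{3.6}$$

Combining these bounds with (3.3)–(3.5) and $\log\Lambda\le\sigma^{-1}\Lambda^\sigma$, we obtain
$$\|W\|_3\lesssim N,\qquad\|W\|_1\lesssim\sigma^{-1}m(\Lambda+N/m)^\sigma.$$
This proves (b).

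**Step 4: proof of (c).** Constants may now depend on $G$. Take $b=0$ in Step 3. The horizontal term is estimated as before. By (3.5) and (3.6), the terms coming from $P^1$ and $P^2$ are $O(\sqrt{mN})$. It remains to bound $\int J[u]\,\partial_3\phi$, where
$$J[u]=\big(|u|^2+2\Gamma^0*(u\otimes u)\big)u_3 .$$

Let $(\chi_j)$ be a smooth partition of unity formed by the integer translates of a function supported in $(-1,1)^3$. Fix $j$. On $I_j$ write $u=\bar u+u'$, where $\bar u(x_h)$ is the vertical mean of $u$. The two-dimensional Gagliardo–Nirenberg inequality and the Poincaré and Sobolev inequalities give, on $I_j$,
$$\|\bar u\|_6\lesssim\alpha_j^{1/3}n_j^{2/3},\qquad\|u'\|_{3/2}\lesssim\min\{1,\alpha_j\},\qquad\|u'\|_{12/5}^2\le\|u'\|_{3/2}\|u'\|_6\lesssim n_j .$$

Apply the anisotropic Sobolev inequality $\|f\|_{9/2}^3\lesssim\|\partial_3f\|_{3/2}\|\nabla_hf\|_2^2$ (see [4, 6]) to a cutoff of $u'$. On $j+(-3,3)^3$ it gives $\|u'\|_{9/2}^3\lesssim n_j^2$, and hence
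$$\|u'\|_3^3\le\|u'\|_{3/2}^{3/4}\|u'\|_{9/2}^{9/4}\lesssim\alpha_j^{1/2}n_j^{3/2}.$$

On the support of $\chi_j$, the function $J[\bar u]$ does not depend on $x_3$, so $\int J[\bar u]\,\partial_3(\chi_j\phi)=0$. The difference $J[u]-J[\bar u]$ is a sum of trilinear terms with one, two or three factors $u'$. We estimate them by Hölder's inequality with exponents $(6,6,\frac32)$, $(6,\frac{12}5,\frac{12}5)$ and $(3,3,3)$, using the Calderón–Zygmund bound for $\Gamma^0$. Since $\alpha_j\le n_j$, this yields
$$\Big|\int J[u]\,\partial_3(\chi_j\phi)\Big|\lesssim\phi(j)\,\alpha_j^{1/3}n_j^{5/3}.$$
Summing over $j$ with (3.2) proves (c). ∎

## 4. The differential inequality

The next lemma is the central point. At a maximizer, either the dissipation is comparable to the energy, or the directional derivative is not small.

**Lemma 4.1.** *There is $\eta=\eta(\gamma)\in(0,1/25)$ with the following property. In the setting of Lemma 2.2, assume (3.1), $\varepsilon\le\eta$ and $D\le\eta m$. Then $\varepsilon\lesssim a\log\Lambda$.*

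*Proof.* **Step 1: the disc is wide.** A direct computation gives
$$-R^2\Delta_h\phi=\tfrac32(1-\vartheta)\big(2-\tfrac72\vartheta\big)\phi\ge\big(3-\tfrac{33}4\vartheta\big)\phi .$$
By (2.2) and (2.4), $\int|u|^2|\nabla_h\phi|^2/\phi\le3\varepsilon^2$. Therefore
$$3m\le3E\le\tfrac{11}2Q+R^2\int\nabla_h|u|^2\cdot\nabla_h\phi\le11\varepsilon^2R^2+4\varepsilon R^2\sqrt D .$$
Both $\varepsilon^2$ and $D$ are at most $\eta m$, so $\sqrt m\le5\sqrt\eta\,\varepsilon R^2$. Since $\sqrt m\ge\varepsilon$, this forces $R>1$. Hence
$$Q=2\varepsilon^2R^2,\qquad\varepsilon^2\le\varepsilon\sqrt m\le3\sqrt\eta\,Q,\qquad m\le R^2Q .\tag{4.1}$$

**Step 2: optimality of the thickness.** Let $\chi=\chi_0(x_h/R)$, where $0\le\chi_0\le1$ is smooth, equals $1$ for $|y|\le3$, and vanishes for $|y|\ge4$.

We have $\partial_3(x_3\phi)\le\phi$ everywhere, and $\frac32\vartheta\ge\frac{27}{20}>\frac43$ where $\chi\ne1$. Thus
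$$\int(1-\chi)|u|^2\partial_3(x_3\phi)\le\tfrac34Q.$$
Put $\psi=x_3\chi\phi$ and write $\partial_3\psi=\partial_b\psi-b\cdot\nabla_h\psi$. Then (2.5) and (3.1) give
$$\tfrac14Q\le\varepsilon^2+C\int|u|^2|\nabla_h\psi|+2\int g|u||\psi|+2a\int|u||\psi| .\tag{4.2}$$

Now $|\nabla_h\psi|\lesssim R^{-1}\vartheta^{1/2}|x_3|\phi$ and $|\psi|^3\le\phi$. Since $N\le2m$, Lemma 3.1(a) yields
$$\int|u|^2|\nabla_h\psi|\lesssim R^{-1}\sqrt{Qm}\lesssim\varepsilon\sqrt m,\qquad\int g|u||\psi|\le\varepsilon\|u\|_{3,\phi}\lesssim\varepsilon\sqrt m .$$
By (4.1), the first three terms on the right of (4.2) add up to at most $C\sqrt\eta\,Q$. We fix $\eta$ so that this is at most $Q/8$. Then $Q\le16a\int|u||\psi|$.

Finally, use Cauchy–Schwarz, (4.1), and the bound $R^2\le3\Lambda$ from (2.6):
$$\Big(\int|u||\psi|\Big)^2\le\int_{|x_h|\le4R}\langle x_h\rangle^2|u|^2\phi\ \int_{|x_h|\le4R}\frac{x_3^2\,\phi}{\langle x_h\rangle^2}\lesssim(m+R^2Q)\log\Lambda\lesssim\frac{Q^2}{\varepsilon^2}\log\Lambda .$$
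Since $Q>0$, we conclude that $\varepsilon\lesssim a\sqrt{\log\Lambda}\le a\log\Lambda$. ∎

**Proposition 4.2.** *There is $\varepsilon_0(\gamma)>0$ such that the following holds for $\varepsilon\le\varepsilon_0$ and $\lambda\ge0$. If (3.1) holds at time $t$ and $M_\lambda(t)\ge\varepsilon$, then at every maximizer*
$$\partial_t\mathcal E\le\frac{C}{\varepsilon^2\sigma}\,a\,M_0(t)^{1+\sigma}\qquad\text{for all }0<\sigma\le\tfrac12 .$$

*Proof.* The normalization multiplies both $\partial_t\mathcal E$ and $a$ by $H^2$, and it preserves $\|g\|_{3/2}$. So we may assume that the maximizer is $(0,R,1)$. We may also assume $\partial_t\mathcal E>0$.

By (2.3), (2.6) and Lemma 3.1(a), $2D\le F\lesssim m\sqrt N$. Hence $N\lesssim m+m^2\lesssim m\Lambda$. Lemma 3.1(b) and (2.4) now give
$$\partial_t\mathcal E+2D\le C_1\varepsilon(D+m)+C\sigma^{-1}am\Lambda^\sigma .$$
Choose $\varepsilon_0\le\eta$ with $C_1\varepsilon_0\le\eta$. Then
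$$\partial_t\mathcal E\le(\eta m-D)+C\sigma^{-1}am\Lambda^\sigma .$$
If $\eta m-D>0$, Lemma 4.1 bounds this term by $C\varepsilon^{-1}am\log\Lambda$. So in all cases
$$\partial_t\mathcal E\lesssim\varepsilon^{-1}\sigma^{-1}am\Lambda^\sigma\le\varepsilon^{-2}\sigma^{-1}a\,m^{1+\sigma}.$$
Since $m\le M_0(t)$, the proposition follows. ∎

## 5. Proofs of Theorem 2 and Corollary 3

Rotate so that $\mathbf e=e_3$. Fix $\varepsilon\le\varepsilon_0$, subject to one further absolute smallness condition in Step 3, and put $\varepsilon_*=\gamma\varepsilon$. After replacing $a$ by $a/\gamma$, condition (3.1) holds at almost every time with $b=\beta_h/\beta_3$.

Let $f_\lambda=\max\{M_\lambda,\varepsilon\}$, and let $t$ be a point of differentiability of $f_\lambda$. If $f_\lambda(t)=\varepsilon$, then $f_\lambda'(t)=0$. Otherwise $f_\lambda'(t)$ equals $\partial_t\mathcal E$ at a maximizer, because the penalized energy with frozen parameters touches $f_\lambda$ from below at $t$. So, for almost every $t$,
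$$f_\lambda'(t)\le\frac{C_\varepsilon}{\sigma}\,a(t)\,f_0(t)^{1+\sigma}\qquad\text{for all }0<\sigma\le\tfrac12 ,\tag{5.1}$$
with $C_\varepsilon$ independent of $\lambda$.

**Step 1: $f_0$ is bounded.** For $\lambda=0$, (5.1) is the hypothesis of the iteration lemma [15, Lemma 2.1]. For completeness we give a direct argument. Taking $\sigma=1/\log(e^2+f_0(t))$, we get
$$\frac d{dt}\log\log(e^2+f_0)\le eC_\varepsilon a.$$
Hence $f_0\le A$ on $[T/2,T)$ for some $A<\infty$.

**Step 2: smallness at small scales.** By (5.1), $f_\lambda'\le2C_\varepsilon A^{3/2}a$ on $[T/2,T)$, for every $\lambda$. Choose $t_0\in[T/2,T)$ with
$$2C_\varepsilon A^{3/2}\int_{t_0}^Ta\le\varepsilon.$$
By Lemma 2.1 there is $\lambda>0$ with $f_\lambda(t_0)=\varepsilon$. Then $M_\lambda\le2\varepsilon$ on $[t_0,T)$. Taking $R=H=r$, we obtain
$$\int_{B(z,r)}|u(t)|^2\le24\,\varepsilon r\qquad(z\in\mathbb R^3,\ \ r\le r_0:=1/\lambda,\ \ t_0\le t<T).\tag{5.2}$$

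**Step 3: continuation.** Let $S$ now denote the Hardy–Littlewood maximal function of $|\nabla^2u|$. Comparing $\nabla u$ with its mollification at scale $r\le r_0$ and using (5.2), we get
$$|\nabla u|\lesssim rS+\sqrt\varepsilon\,r^{-2}.$$
If $S\ge\sqrt\varepsilon\, r_0^{-3}$, take $r^3=\sqrt\varepsilon/S$. Otherwise take $r=r_0$. This gives
$$|\nabla u|^3\lesssim\sqrt\varepsilon\,\big(S^2+r_0^{-2}|\nabla u|^2\big).$$
Hence, with an absolute constant $C$,
$$\frac12\frac d{dt}\|\nabla u\|_2^2+\|\nabla^2u\|_2^2\le\int|\nabla u|^3\le C\sqrt\varepsilon\,\big(\|\nabla^2u\|_2^2+r_0^{-2}\|\nabla u\|_2^2\big).$$
If $C\sqrt\varepsilon\le1$, Gronwall's inequality bounds $\|\nabla u\|_2$ on $[t_0,T)$. Theorem 2 is proved. ∎

**Proof of Corollary 3.** If $q=\infty$, take $a=n$. If $q<\infty$, we may assume $n>0$. Take $a=Bn^p$ with a large constant $B$. Since $p=q/(q-\frac32)$,
$$\int\big(|\beta\cdot\nabla u|-a\big)_+^{3/2}\le\frac32\int_a^\infty s^{1/2}\Big(\frac ns\Big)^q\,ds=\frac3{2q-3}B^{3/2-q}.$$
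This is at most $\varepsilon_*^{3/2}$ for large $B$, so Theorem 2 applies.

For the last assertion, take $\mathbf e=(1,1,1)/\sqrt3$ and let $\beta(t)$ be a coordinate vector attaining the minimum. ∎

The choice $\beta\equiv e_3$ proves Theorem 1 for $q>3/2$.

## 6. The endpoint $q=3/2$

Assume $\|\partial_3u(t)\|_{3/2}\le G$ for almost every $t$. By Fatou's lemma this holds for every $t\in(0,T)$. In this section $\varepsilon=1/4$, $\lambda=0$, and constants may depend on $G$.

Suppose that $m\ge1$, $M_0(t)\le m$ and $1\le R^2/H^2\le48m$. Then (2.7) holds after normalization, whether or not $(z,R,H)$ is a maximizer. By (2.3), Lemma 3.1(c) and Young's inequality,
$$\partial_t\mathcal E+\int|\nabla u(z+x)|^2\phi_{R,H}\,dx\le Cm\Big(\frac1{H^2}+\frac{R\,\partial_R\mathcal E}{R^2}\Big).\tag{6.1}$$

### 6.1 The penalized energy stays bounded

**Proposition 6.1.** *$M_0$ is bounded on $[T/2,T)$.*

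*Proof.* Suppose not. For each large integer $m$, let $t_m$ be the first time in $[T/2,T)$ at which $M_0=m$. Then $t_m\to T$.

Take a maximizer at $t_m$. By (2.1), its thickness $H$ tends to $0$ as $m\to\infty$. Normalize it to $(0,R,1)$ and shift $t_m$ to $0$. The rescaled solution, still called $u$, satisfies $M_0\le m$ on a time interval ending at $0$ whose length tends to infinity.

**Step 1: concentration at time $0$.** At the maximizer $\partial_t\mathcal E\ge0$. So (6.1) and (2.4) give $D\lesssim m$. By (2.5) and Lemma 3.1(a),
$$Q\le\varepsilon^2+2G\|u\|_{3,\phi}\lesssim\sqrt m .$$
By (2.4), either $R=1$ or $R^2=8Q$. Hence $R^2\lesssim\sqrt m$.

For $L\ge1$, the definition of $Q$ and Lemma 3.1(a) give
$$\int_{\max\{|x_h|,|x_3|\}\ge L}|u|^2\phi\lesssim Q+\frac{QR^2+m}{L^2}\lesssim\sqrt m+\frac m{L^2}.$$
So, for a fixed large $L$ and all large $m$,
$$\int_{B(0,2L)}|u(0)|^2\ge m/2,\qquad\|u(0)\|_{H^1(B(0,2L))}^2\lesssim m .\tag{6.2}$$

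**Step 2: a thicker disc.** For $H\ge1$ we have $|x_3\phi_{R,H}|^3\le H^4\phi$. At time $0$ this gives
$$|H\partial_H\mathcal E|=2\Big|\int x_3\phi_{R,H}\,u\cdot\partial_3u\Big|\le2GH^{4/3}\|u\|_{3,\phi}\lesssim H^{4/3}\sqrt m .$$
Fix a large number $K$ and put $R'=K^2m^{1/4}\ge R$. Since $\mathcal E$ increases with $R$,
$$\mathcal E(0;0,R',K)\ge m-CK^{4/3}\sqrt m .$$
Here and below, $C$ is independent of $K$.

For $-K^4\le s\le0$ and large $m$, define
$$v_m(s,x)=m^{-1/2}u(m^{-1/2}s,x),$$
$$X(s)=m^{-1/2}\Big(m+\tfrac14K^2\sqrt m-\mathcal E(m^{-1/2}s;0,R',K)\Big).$$
Then $X(0)\le CK^2$.

The bound $M_0\le m$ gives $\mathcal E(\,\cdot\,;0,2R',K)\le m+\frac14K^2\sqrt m$. If $\vartheta'$ denotes $\vartheta$ with $R'$ in place of $R$, then
$$\phi_{2R',K}=\big(1-\tfrac34\vartheta'\big)^{-3/4}\phi_{R',K}\ge\big(1+\tfrac9{16}\vartheta'\big)\phi_{R',K}.$$
It follows that $0\le R\,\partial_R\mathcal E\le3\sqrt m\,X$ at the parameters $(0,R',K)$. Dividing (6.1) at these parameters by $m$, we obtain
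$$\int|\nabla v_m|^2\phi_{R',K}\le X'(s)+CK^{-2}+CK^{-4}X(s).$$
Gronwall's inequality, applied backward from $s=0$, gives $X\le CK^2$ on $[-K^4,0]$. Integrating, we find
$$\int_{-K^4}^0\int|\nabla v_m|^2\phi_{R',K}\,dx\,ds\le CK^2 .\tag{6.3}$$

**Step 3: the Euler limit.** The field $v_m$ solves the Navier–Stokes equations with viscosity $m^{-1/2}$. It satisfies
$$\int_{B(z,r)}|v_m|^2\le Cr,\qquad\|\partial_3v_m\|_{3/2}\le Gm^{-1/2}.$$
By (6.3) and Lemma 3.1(a), the functions $\nabla v_m$, $|v_m|^2$ and the pressures are bounded in $L^2$ on compact subsets of $(-\infty,0]\times\mathbb R^3$.

By the Aubin–Lions lemma and a diagonal argument, a subsequence converges to a weak Euler solution $v$ on $(-\infty,0]$. The convergence holds in $L^2_{\rm loc}$ and in $C([-K^4,0];H^{-1}_{\rm loc})$ for every $K$. By (6.2) and Rellich's theorem, $v(0)\ne0$.

The limit does not depend on $x_3$. The bound on balls and (6.3) therefore give
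$$\sup_s\|v(s)\|_{L^2(\mathbb R^2)}\le C,\qquad\int_{-K^4}^0\|\nabla v\|^2_{L^2(\mathbb R^2)}\,ds\le CK^2 .\tag{6.4}$$

By the equation, the limiting pressure gradient does not depend on $x_3$. Its third component is therefore constant in space, and it vanishes because $v\in L^\infty_sL^2(\mathbb R^2)$. Hence both $f=v_3$ and $f=\partial_1v_2-\partial_2v_1$ solve
$$\partial_sf+\operatorname{div}_h(v_hf)=0,\qquad\operatorname{div}_hv_h=0 .$$

We now mollify this equation in space. By the DiPerna–Lions lemma [8, Lemma II.1], at almost every time the commutator tends to $0$ in $L^1_{\rm loc}$, and its $L^1$ norm is at most $C\|\nabla v\|_2\|f\|_2$. This bound is locally integrable in time, so $f$ is a renormalized solution.

Consequently $\int_{\mathbb R^2}\Phi(f)$ is constant in time for every $\Phi\in C^1$ with bounded derivative and $0\le\Phi(y)\le Cy^2$. There is no flux at infinity, because $v_hf$ is integrable. By monotone convergence, $\|\partial_1v_2-\partial_2v_1\|_2^2$ and $\|v_3\|_4^4$ are almost everywhere constant in time.

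Both quantities are at most $C\|\nabla v(s)\|_2^2$, the second by Ladyzhenskaya's inequality. By (6.4) they are at most $CK^{-2}$ for every large $K$, so they vanish. Thus $v=0$ almost everywhere. By continuity in $H^{-1}_{\rm loc}$, also $v(0)=0$, a contradiction. ∎

### 6.2 Exclusion of singular points

Let $\mathcal C_r=(-r^2,0)\times B(0,r)$. A solution is *singular at the origin* if it is unbounded on every $\mathcal C_r$. We use three known results.

**(A) Partial regularity** [3, 13]. A suitable weak solution with $r^{-1}\iint_{\mathcal C_r}|\nabla v|^2\to0$ as $r\to0$ is not singular at the origin. The singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure. A strong solution that cannot be continued beyond $T$ has a singular point at time $T$.

**(B) Compactness and persistence of singularities** [14, 17, 1]. Let $(v_k,P_k)$ be suitable weak solutions, bounded in $L^3\times L^{3/2}$ on $\mathcal C_1$. Then a subsequence of the velocities converges in $L^3(\mathcal C_r)$, for every $r<1$, to a suitable weak solution. If $\|v_k\|_{L^\infty(\mathcal C_r)}\to\infty$ for every $r>0$, the limit is singular at the origin.

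**(C) Backward uniqueness and unique continuation** [9]. Let $\omega$, $\nabla\omega$, $\nabla^2\omega$ and $\partial_t\omega$ be bounded, with $|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$.

* If this holds on $(-1,0)\times\{|x|>L\}$ and $\omega(0)=0$ there, then $\omega$ vanishes on that set.
* If it holds on a strip $I\times\mathbb R^3$ and $\omega=0$ for $|x|>L$, then $\omega$ vanishes on the strip.

Suppose that $u$ does not extend beyond $T$. Translate a singular point at time $T$ to the space-time origin, and put $u^r(t,x)=ru(r^2t,rx)$.

By Proposition 6.1, there is $A<\infty$ such that
$$\int_{B(z,\rho)}|u^r(t)|^2\le A\rho\qquad\text{for all }z,\rho\tag{6.5}$$
on time intervals that exhaust $(-\infty,0)$ as $r\to0$. Apply (6.1) with $R=H=1$, together with Lemma 3.1(a). It follows that $\nabla u^r$, $|u^r|^2$ and the rescaled pressures are bounded in $L^2$ on unit space-time cylinders, uniformly in $r$ and in the cylinder.

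**Step 1: choice of scales.** Let $U$ be the weak $L^2$ limit of $u(t)$ at the blow-up time, and let $U^r=rU(r\,\cdot)$. Then $U^r$ satisfies (6.5), and $\partial_3U\in L^{3/2}$.

The weak $L^2_{\rm loc}$ topology is compact and metrizable on the set of fields satisfying (6.5). So the set $\Omega$ of limit points of $U^r$ as $r\to0$ is nonempty, closed and invariant under scaling.

Let $V\in\Omega$. For each $L$,
$$\|\partial_3U^r\|_{L^{3/2}(B(0,L))}=\|\partial_3U\|_{L^{3/2}(B(0,rL))}\to0,$$
so $V$ does not depend on $x_3$. Then (6.5) gives $V\in L^2(\mathbb R^2)$. Consequently $rV(r\,\cdot)\to0$ in $L^2_{\rm loc}$ as $r\to0$, and hence $0\in\Omega$.

Choose $r_k\to0$ with $U^{r_k}\rightharpoonup0$. By (B), a subsequence of $u^{r_k}$ converges to a suitable weak solution $v$ on $(-\infty,0)\times\mathbb R^3$ that is singular at the origin. The limit inherits (6.5), the uniform local bounds, and $\|\partial_3v\|_{L^\infty_tL^{3/2}_x}\le G$. The time derivatives of $u^{r_k}$ are locally bounded in $L^2_tH^{-1}_x$, so $v(0)=0$.

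**Step 2: $v$ is bounded on $(-2,0)\times\{|x|>L\}$ for some $L$.** Otherwise there are $t_k\in[-2,0]$ and $|x_k|\to\infty$ such that the translates $v_k=v(t_k+\cdot\,,x_k+\cdot\,)$ satisfy $\|v_k\|_{L^\infty(\mathcal C_{1/k})}\ge k$. By (B), a subsequence converges to a suitable weak solution $w$ that is singular at the origin.

Since $\partial_3v\in L^{3/2}((-3,0)\times\mathbb R^3)$, we have $\partial_3w=0$. Hence
$$\frac1r\iint_{\mathcal C_r}|\nabla w|^2\le2\int_{-r^2}^0\int_{|x_h|<r}|\nabla w|^2\,dx_h\,dt\longrightarrow0 .$$
This contradicts (A).

**Step 3: conclusion.** By interior regularity and the uniform local bounds, all spatial derivatives of $v$ are bounded on $(-1,0)\times\{|x|>L+1\}$. There $\omega=\operatorname{curl}v$ satisfies the inequality in (C), and $\omega(0)=0$. So $\omega$ vanishes on this set.

By (A) and Step 2, almost every $t\in(-1,0)$ lies in an open interval $I$ such that $v$ and its spatial derivatives are bounded on $I\times\mathbb R^3$. By (C), $\omega(t)=0$ on $\mathbb R^3$ for these $t$. Then $v(t)$ is harmonic, and (6.5) forces $v(t)=0$.

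This contradicts the singularity of $v$ at the origin. Theorem 1 is proved. ∎
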